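\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Central limit theorem for the number of solutions of random $k$-SAT
and Malliavin calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every $k\geq 3$ and every clause density below the
satisfiability threshold, the logarithm of the number of solutions of a random
$k$-SAT formula is asymptotically normal, with fluctuations of order
$\sqrt{n}$. The proof uses Malliavin calculus on the Poisson space and requires
no decay of correlations. We also obtain a tail estimate for nearly frozen
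variables, valid in the whole satisfiable phase, and the convergence of the
entropy per variable.

\textbf{RUNNING HEAD: } Central limit theorem for random $k$-SAT
\end{abstract}

\section{Introduction}

Consider a formula made of $m=\lfloor \alpha n\rfloor$ independent clauses on
$n$ Boolean variables, each one uniformly distributed among the
$2^{k}\binom{n}{k}$ clauses with $k$ distinct variables. Let $Z_{n}$ be its
number of solutions, and let
\begin{equation*}
\alpha _{s}=\sup \{\alpha :\limsup_{n\rightarrow \infty }P(Z_{n}>0)>0\}
\end{equation*}
be the satisfiability threshold. For $k=2$ and $0<\alpha <\alpha _{s}$, the
following two facts are known:

\begin{description}
\item[i)] $n^{-1}\log Z_{n}$ converges in probability (Achlioptas et al.
\cite{Ach}),

\item[ii)] $\log Z_{n}$ is asymptotically normal, with fluctuations of order
$\sqrt{n}$ (Chatterjee et al. \cite{2sat}).
\end{description}

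Both proofs rely on the uniqueness of the Gibbs measure on the limiting tree.
For $k\geq 3$ this property is expected to fail well below $\alpha _{s}$. Near
the threshold the solutions should condense on a few clusters, inside which
many variables are frozen \cite{KMRSZ}.

Several results on the first order are available when $k\geq 3$. Abbe and
Montanari \cite{AM} studied the concentration of $n^{-1}\log Z_{n}$, and its
limit was computed in \cite{Uniq} up to the Gibbs uniqueness threshold. If
violated clauses are penalized instead of forbidden, the free energy converges
\cite{BGT}, and Panchenko \cite{Pa1} has recently proved the M\'{e}zard--Parisi
formula for its limit. On the side of fluctuations, Cao \cite{Cao} obtained
central limit theorems for optimization problems on sparse graphs under a
local approximation hypothesis, and the Ising model is treated in \cite{Ising}.
We know of no limit law for the fluctuations of $\log Z_{n}$ when $k\geq 3$, at
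any positive density.

Our purpose is to extend i) and ii) to all $k\geq 3$ and all
$0<\alpha <\alpha _{s}$. We show that, for some $\sigma >0$,
\begin{equation}
\frac{\log Z_{n}-\E[\log Z_{n}\mid Z_{n}>0]}{\sqrt{n}}
\overset{\mathcal{L}}{\underset{n\rightarrow \infty }{\longrightarrow }}
N(0,\sigma ^{2}).  \label{main}
\end{equation}

The method comes from Nualart and Ortiz-Latorre \cite{NO}. They use the
identity $\delta D=-L$ to derive the equation
$\varphi ^{\prime }(t)=-\sigma ^{2}t\varphi (t)$ for a limiting characteristic
function. They also observe (\cite{NO}, Theorem 8 and Remark 9) that, given a
bound on $\E\Vert DF\Vert ^{2}$, one only has to understand each chaotic
projection of $F$, and not $DF$ itself. This is decisive here, because the
effect of a new clause is not expected to be a local quantity in the condensed
phase. We work on the Poisson space, where Malliavin calculus was applied to
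normal approximation in \cite{PSTU}, and we prove that only tuples of clauses
forming a tree contribute to each projection.

The main difficulty is the bound on the derivative, since one clause may
destroy almost all the solutions. We look at variables that happen to be
strongly biased by pendant clauses. In every formula outside a very small
exceptional set, few of them disobey their bias. On the other hand, a bounded
bias cannot release a deeply frozen variable. Comparing these two facts shows
that the probability of extensive freezing at depth $t$ is halved each time $t$
increases by a constant.

Three further ingredients are borrowed. The first is the interpolation method
\cite{GT,FL,BGT}, which Salez \cite{Sa} used to prove concavity in the degree
distribution. The second is the replacement of a short constraint by a batch of
ordinary clauses, a device from the theory of sharp thresholds \cite{AF,AM}.
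The third is the deletion of a variable, as in the cavity method. Our proof
shows in passing that $P(Z_{n}>0)\rightarrow 1$ for $\alpha <\alpha _{s}$. We
claim no priority for this consequence: see \cite{DSS} for large $k$, and
\cite{Pa2} for recent work on the threshold for general $k$.

Section 2 fixes the notation and recalls the interpolation inequality. Section
3 concerns local statistics of the Gibbs measure, and Section 4 contains the
estimate on frozen variables. In Section 5 we prove a central limit theorem for
a Poisson number of clauses with a large penalty, and in Section 6 we deduce
(\ref{main}).

\section{Preliminaries and notation}

We fix $k\geq 3$ and $0<\alpha <\alpha _{s}$, as well as a density
$\alpha ^{\prime }>\alpha $ at which $\limsup_{n}P(Z_{n}>0)>0$.

An assignment is a point $x\in \{-1,1\}^{n}$, and a literal is one of the $2n$
statements $x_{v}=\pm 1$. A clause is a set of $k$ literals on distinct
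variables, and it is violated when all of them are false. A formula is a finite
multiset of clauses, and $+$ denotes the union of formulas. We write $H_{G}(x)$
for the number of clauses of $G$ violated by $x$, and $Z(G)$ for the number of
zeros of $H_{G}$.

A formula, together with its set of variables, is a \textit{tree} or a
\textit{forest} if its clause-variable incidence graph is one. A single
variable is a tree. A \textit{placement} $\iota $ of a forest is an injection
of its variables into $\{1,\ldots ,n\}$, combined with a change of sign of some
of them. Isomorphisms may also change signs. A forest has a solution in which
any one prescribed literal is true: take its variable as a root, and satisfy
each clause by one of its children.

Let $\lambda $ be the uniform measure on clauses with total mass $\alpha n$.
From now on $G$ is a Poisson process with intensity $\lambda $, and $N$ is its
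number of clauses. Each clause has mass of order $n^{1-k}$. Hence the
$j$-tuples of clauses isomorphic to a given forest with $c$ components have
$\lambda ^{j}$-measure asymptotic to a positive multiple of $n^{c}$. The
connected $j$-tuples that are not trees have measure $O(1)$.

The following facts can be found in Last and Penrose \cite{LP}. The Mecke
formula states that
$\E\sum_{e\in G}u(G,e)=\int \E[u(G+e,e)]\lambda (de)$. The derivative of
$X=X(G)$ is $D_{e}X=X(G+e)-X(G)$, and $D^{j}$ denotes its iterates. A square
integrable $X$ has the chaos expansion
\begin{equation*}
X=\E X+\sum_{j\geq 1}\frac{1}{j!}I_{j}(f_{j}),\qquad f_{j}=\E[D^{j}X],
\end{equation*}
and $\E[I_{j}(g)^{2}]=j!\int g^{2}d\lambda ^{j}$ for symmetric $g$. The identity
$\delta D=-L$ takes the form
$j\E[I_{j}(g)U]=\E\int D_{e}I_{j}(g)\,D_{e}U\,\lambda (de)$. Its iteration gives
$\E[I_{j}(g)U]=\int g\,\E[D^{j}U]\,d\lambda ^{j}$, and therefore, for all square
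integrable $U$,
\begin{equation}
\E[(X-\E X)U]=\sum_{j\geq 1}\frac{1}{j!}\int f_{j}\,\E[D^{j}U]\,d\lambda ^{j}.
\label{cov}
\end{equation}
Applying this to $D^{i}X$ we get
\begin{equation}
\int \E[(D^{i}X)^{2}]\,d\lambda ^{i}=\sum_{j\geq i}\frac{1}{(j-i)!}\int
f_{j}^{2}\,d\lambda ^{j}.  \label{energy}
\end{equation}

We say that an event has \textit{overwhelming probability} if its complement
has probability $O(n^{-A})$ for every $A$. Suppose that
$|D_{e}X|\leq Cn^{1/8}$ for all clauses and formulas. Azuma's inequality given
$N$, together with the Poisson tail bound for $N$, shows that for each fixed
$\xi >0$
\begin{equation}
|X-\E X|\leq \xi n\quad \text{with overwhelming probability.}  \label{conc}
\end{equation}
This remains true if the clauses carry independent marks.

For $\beta >0$ put $\kappa =1-e^{-\beta }$ and
\begin{equation*}
F_{\beta }(G)=\log \sum_{x}e^{-\beta H_{G}(x)}.
\end{equation*}
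A \textit{weight} is a nonnegative function $\omega \not\equiv 0$ of $x$, given
with a set $S$ of variables such that $\omega $ depends only on $x_{S}$. We
denote by $\mu _{G,\omega }$ the probability proportional to
$\omega e^{-\beta H_{G}}$, and we omit $\omega $ when it is constant. For a
literal $\ell $, the number $\mu _{G,\omega }(\ell )$ is the probability that
$\ell $ is true. Let $N_{S}$ be the number of clauses meeting $S$. By resetting
$x_{S}$ to a maximizer of $\omega $, we see that
\begin{equation}
\mu _{G,\omega }\leq 2^{|S|}e^{\beta N_{S}}\mu _{G}.  \label{weight}
\end{equation}

A \textit{base} is a real function $B$ on $\{-1,1\}^{V}$, where $V$ is a finite
set with a distinguished subset $V_{1}$ of at least $k$ elements. Given
$\beta ,\alpha _{1}>0$, let $G_{1}$ be a Poisson formula on $V_{1}$ with
$\alpha _{1}|V_{1}|$ clauses on average, and set
\begin{equation*}
\Psi (B)=\E\log \sum_{x}e^{B(x)-\beta H_{G_{1}}(x)}.
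\end{equation*}
Bases on disjoint sets are added by summing the functions and joining the
distinguished subsets. The next inequality is classical \cite{FL,BGT}.

\begin{lemma}
\label{interp}There is $C=C(\alpha _{1},k)$ such that
$\Psi (B_{1}\oplus \cdots \oplus B_{r})\geq \sum_{i=1}^{r}\Psi (B_{i})-C\beta r$.
\end{lemma}

\begin{proof}
We may draw the literals of each clause independently, since this affects
$O(r)$ clauses on average. For $t\in \lbrack 0,1]$, put clauses with density
$t\alpha _{1}$ on the union $V_{1}$ of the distinguished subsets, and with
density $(1-t)\alpha _{1}$ on each one of them. Let $\mu $ be the resulting
Gibbs measure and let $a_{i}$ be the relative size of the $i$th subset. Given
$j$ assignments, let $Q_{i}$ be the proportion of literals on that subset which
are false in all of them. Expanding the logarithm, we find that the derivative
in $t$ of the mean free energy is
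\begin{equation*}
\alpha _{1}|V_{1}|\sum_{j\geq 1}\frac{\kappa ^{j}}{j}\,\E\,\mu ^{\otimes j}
\Big(\sum_{i}a_{i}Q_{i}^{k}-\big(\sum_{i}a_{i}Q_{i}\big)^{k}\Big)\geq 0.
\end{equation*}
\end{proof}

Taking null bases, we see that $p_{\beta }(\alpha )=\lim_{n}\E F_{\beta }/n$
exists. It decreases in $\alpha $ and $\beta $. By the choice of
$\alpha ^{\prime }$ and concentration, $p_{\beta }(\alpha ^{\prime })\geq 0$ for
all $\beta $. Consequently,
\begin{equation*}
p=\lim_{\beta \rightarrow \infty }p_{\beta }(\alpha )\in \lbrack 0,\log 2].
\end{equation*}
Since $F_{\beta }\leq n\log 2-\beta \min H_{G}$ and $\beta $ is arbitrary, we
also have
\begin{equation}
\E\min_{x}H_{G^{\prime }}(x)=o(n)  \label{maxsat}
\end{equation}
for a random formula $G^{\prime }$ with density at most $\alpha ^{\prime }$. We
will write $p_{\beta }=p_{\beta }(\alpha )$ and $\beta _{n}=n^{1/8}$.

\section{Local statistics}

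Pendant clauses act on a literal $\ell $ as an external field. We use two
families of them, indexed by $d\geq 1$. All their variables, except that of
$\ell $, are called \textit{private}.

The \textit{strong field} consists of $d$ clauses, each made of $\ell $ and
$k-1$ private literals of its own. Summing over the private variables produces
a multiple of $1-y\mathbf{1}_{\{\ell \text{ false}\}}$, where
\begin{equation*}
1-y=e^{-\theta }=(1-\kappa 2^{1-k})^{d}.
\end{equation*}
Notice that $2^{-k}d\leq \theta \leq d$ when $\beta \geq 1$.

The \textit{weak field} consists of one clause made of $\ell $ and $k-1$
private literals, with a strong field attached to one of the latter. It
produces a factor of the same form, with
$y=\kappa 2^{2-k}/(1+e^{\theta })$.

In both cases the field changes the probability $q$ that $\ell $ is false into
\begin{equation}
M_{y}(q)=\frac{(1-y)q}{1-yq},  \label{My}
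\end{equation}
provided that the private variables occur nowhere else.

Given $\xi >0$ and $\beta _{0}\geq 1$, we will consider the condition
\begin{equation}
\beta _{0}\leq \beta \leq \beta _{n}\quad \text{and}\quad \E F_{\beta }\geq
n(p-\xi ).  \label{star}
\end{equation}
The following proposition says that, under this condition, the response to a
field does not depend on the formula. The error in (\ref{local}) is
proportional to $\E U$, which will allow us to use it on rare events.

\begin{proposition}
\label{PropLocal}Let $T$ be a tree and $\ell $ a literal on one of its
variables. Let $\widehat{T}$ be obtained by attaching a strong or weak field to
$\ell $. For every $\zeta >0$ there are $\xi \in (0,\zeta )$,
$\beta _{0}\geq 1$, $w\geq 0$, $K$ and $n_{0}$ with the following property.
Suppose that $n\geq n_{0}$, that (\ref{star}) holds, and that $\omega $ is a
weight with $|S|\leq \xi n/\beta $. Then there are a $\sigma $-field
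$\mathcal{G}\supseteq \sigma (G)$ and a random placement $\iota $ of
$\widehat{T}$ such that:

\begin{description}
\item[i)] Outside an event in $\mathcal{G}$ of probability at most $n^{-10}$,
the private variables are placed outside $S$ and occur in no clause of $G$;
the law of $\iota $ given $\mathcal{G}$ is at most $K$ times the uniform law;
and the conditional law of its restriction to $T$ is within $\zeta $ of the
uniform law in total variation.

\item[ii)] If $G^{+}=G+\iota \widehat{T}$, then every function $U$ from
formulas to $[0,1]$ satisfies
\begin{equation}
\left\vert \E\big[U(G^{+})\,\mu _{G^{+},\omega }(\iota \ell \text{ false})\big]
-w\,\E U(G)\right\vert \leq \zeta \,\E U(G)+n^{-10}.  \label{local}
\end{equation}
\end{description}
\end{proposition}

\begin{proof}
We divide the argument into four steps.

\textit{Step 1.} Fix a small $\varepsilon >0$. Let
$V_{0}=\{1,\ldots ,\lfloor \varepsilon n\rfloor \}$ and let $V_{1}$ be its
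complement. Colour red every clause that meets $V_{0}$. Colour each remaining
clause red with probability $\varepsilon $, and blue otherwise. Let
$\mathcal{G}$ be generated by the coloured formula. The red and blue formulas
are independent, and the blue one is a Poisson formula on $V_{1}$ with
$\alpha _{1}|V_{1}|+O(1)$ clauses on average, where
$\alpha _{1}=\alpha (1-\varepsilon )^{k}$. In this proof, isomorphisms preserve
the two types of variables, and placements of $\widehat{T}$ send the private
variables to $V_{0}$ and the others to $V_{1}$.

The red formula $R_{n}$ converges locally to a two-type Galton--Watson tree.
Three entries of its mean matrix are $O(\varepsilon )$, and the entry counting
children in $V_{1}$ of a variable in $V_{0}$ is $O(1)$. So the tree is
subcritical for small $\varepsilon $. Moreover, one clause changes the number
of components in a given isomorphism class by at most $k+1$. It follows that
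\begin{equation}
\frac{1}{n}\#\{\text{components of }R_{n}\text{ in the class }\mathcal{C}\}
\overset{L^{1}}{\longrightarrow }\rho _{\mathcal{C}},  \label{comp}
\end{equation}
and that finitely many classes contain all the variables and red clauses,
except for a set whose expected size is an arbitrarily small multiple of $n$.

Call a placement \textit{present} if $\iota \widehat{T}$ is a component of
$R_{n}$. Let $W(x)$ be the number of present placements for which
$\iota \ell $ is false at $x$. Then $W$ is a sum of terms $W_{\Gamma }$ over the
red components $\Gamma $ isomorphic to $\widehat{T}$, and
$0\leq W_{\Gamma }\leq a$, where $a$ is the number of automorphisms of
$\widehat{T}$.

Take $\xi $ small, to be fixed at the end, and choose $\beta _{0}\geq 1$ with
$p_{\beta _{0}}\leq p+\xi $. Below, $C$ and the constants in $O(\xi )$ and
$O(\sqrt{\xi })$ depend only on $\alpha ,k,\widehat{T}$ and $\varepsilon $.

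\textit{Step 2.} For real $h$ define
\begin{equation*}
g_{n}(h)=\frac{1}{n}\E\log \sum_{x}e^{hW(x)-\beta _{0}H_{G}(x)},\qquad
g(h)=\limsup_{n\rightarrow \infty }g_{n}(h)-p_{\beta _{0}}.
\end{equation*}
We claim that
\begin{equation}
g(h)+g(-h)\leq a^{2}h^{2}.  \label{smooth}
\end{equation}
Take $n^{\prime }$ copies of the base $hW-\beta _{0}H_{R_{n}}$ and $n$ copies of
the base $-hW-\beta _{0}H_{R_{n^{\prime }}}$, on disjoint sets of variables.
Denote their sum by $B$, and the union of their red formulas by $R$. Let $n$
and $n^{\prime }$ tend to infinity in any way. By Lemma \ref{interp},
\begin{equation*}
nn^{\prime }\big(g_{n}(h)+g_{n^{\prime }}(-h)\big)\leq \E\Psi (B)+o(nn^{\prime }).
\end{equation*}

By (\ref{comp}), all but $o(nn^{\prime })$ of the components isomorphic to
$\widehat{T}$ can be arranged in pairs $(\Gamma _{i},\Gamma _{i}^{\prime })$,
with $\Gamma _{i}$ in the first group of copies and $\Gamma _{i}^{\prime }$ in
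the second. At a cost $o(nn^{\prime })$ we replace $B$ by
\begin{equation*}
-\beta _{0}H_{R}+h\sum_{i}\epsilon _{i}(W_{\Gamma _{i}}-W_{\Gamma _{i}^{\prime }}),
\qquad \epsilon _{i}=1.
\end{equation*}
Exchanging $\Gamma _{i}$ and $\Gamma _{i}^{\prime }$ preserves $R$ and the law
of the blue formula, and it changes the sign of $\epsilon _{i}$. Thus $\Psi $
has the same value for all choices of signs. Average over independent uniform
signs. By Jensen's inequality and $\cosh u\leq e^{u^{2}/2}$, this value is at
most $\Psi (-\beta _{0}H_{R})+a^{2}h^{2}nn^{\prime }$.

Finally, by Step 1, the formulas $R$ and $R_{2nn^{\prime }}$ become isomorphic
after deleting $o(nn^{\prime })$ clauses and variables on average. Each
deletion changes $\Psi $ by $O(\beta _{0})$. Therefore
$\E\Psi (-\beta _{0}H_{R})=2nn^{\prime }p_{\beta _{0}}+o(nn^{\prime })$, and
(\ref{smooth}) follows.

The function $g$ is convex, nondecreasing and $a$-Lipschitz, and $g(0)=0$. Let
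$w^{\prime }\in \lbrack 0,a]$ be a subgradient at $0$. Since
$g(-h)\geq -hw^{\prime }$, inequality (\ref{smooth}) gives
\begin{equation}
g(h)\leq hw^{\prime }+a^{2}h^{2}.  \label{gh}
\end{equation}

\textit{Step 3.} Let $h=\pm \sqrt{\xi }$. By (\ref{conc}), (\ref{star}) and
(\ref{gh}), the following inequalities hold with overwhelming probability:
\begin{equation*}
\log \sum_{x}e^{hW-\beta H_{G}}\leq \log \sum_{x}e^{hW-\beta _{0}H_{G}}\leq
n(p+hw^{\prime }+a^{2}h^{2}+2\xi ),
\end{equation*}
\begin{equation*}
F_{\beta }\geq n(p-2\xi ),\qquad N_{S}\leq 2\alpha k\xi n/\beta .
\end{equation*}
Using Jensen's inequality and (\ref{weight}), we obtain
\begin{equation*}
h\,\mu _{G,\omega }(W)\leq \log \mu _{G,\omega }(e^{hW})\leq n(hw^{\prime }+C\xi ).
\end{equation*}
Let $W^{\prime }$ be the part of $W$ coming from placements whose private
variables avoid $S$. Then $|W-W^{\prime }|\leq a|S|\leq a\xi n$. Hence, with
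overwhelming probability, uniformly in $\beta $ and $\omega $,
\begin{equation}
|\mu _{G,\omega }(W^{\prime })-nw^{\prime }|\leq C\sqrt{\xi }\,n.  \label{Wconc}
\end{equation}

\textit{Step 4.} Let $\mathcal{V}$ be the set of placements of $\widehat{T}$
that meet no red clause and whose private variables avoid $S$. The Mecke
formula gives
\begin{equation}
\E[U(G)\mu _{G,\omega }(W^{\prime })]=c_{n}\,\E\sum_{\iota \in \mathcal{V}}
U(G+\iota \widehat{T})\,\mu _{G+\iota \widehat{T},\omega }(\iota \ell \text{ false}),
\label{mecke}
\end{equation}
where $c_{n}$ is the product of the red intensities of the clauses of
$\iota \widehat{T}$, which does not depend on $\iota $.

By (\ref{conc}), with overwhelming probability the variables that meet no red
clause number $(\pi _{0}+O(\xi ))n$ in $V_{0}\setminus S$ and
$(\pi _{1}+O(\xi ))n$ in $V_{1}$. Here $\pi _{0}=\varepsilon e^{-\alpha k}$ and
$\pi _{1}\geq (1-\varepsilon )e^{-\alpha k^{2}\varepsilon }$. On this event
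$c_{n}|\mathcal{V}|=(1+O(\xi ))\rho n$, for a constant $\rho >0$ depending only
on $\alpha ,k,\widehat{T},\varepsilon $. In all cases $c_{n}|\mathcal{V}|\leq Cn$.

Given $\mathcal{G}$, choose $\iota $ uniformly in $\mathcal{V}$, or arbitrarily
if $\mathcal{V}$ is empty. Property i) holds if $\varepsilon $, and then $\xi $,
are small enough. All the terms in (\ref{mecke}) are nonnegative, so
(\ref{Wconc}) implies
\begin{equation*}
\E\big[U(G^{+})\mu _{G^{+},\omega }(\iota \ell \text{ false})\big]
=\big(w^{\prime }/\rho +O(\sqrt{\xi })\big)\E U(G)+O(n^{-11}).
\end{equation*}
This proves ii), with $w=w^{\prime }/\rho $ and $\xi $ small enough.
\end{proof}

\section{Frozen variables}

The first lemma uses the room between $\alpha $ and $\alpha ^{\prime }$ to show
that most of a small set of fields can be obeyed. For fixed
$\beta ,\theta >0$ set
\begin{equation*}
\Phi _{n}(i)=\E\log \sum_{x}\exp \big(-\beta H_{G}(x)-\theta \,\#\{v\leq
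i:x_{v}=-1\}\big).
\end{equation*}

\begin{lemma}
\label{replace}Let $L\geq 1$ and $J\geq 2$ be integers with
$\alpha +L/J<\alpha ^{\prime }$. Then
$\Phi _{Jj}(j)\geq -4\theta L^{-1/k}j-o(j)$ as $j\rightarrow \infty $.
\end{lemma}

\begin{proof}
Put $n=Jj$ and take an integer $A\geq \beta /\theta $. Let $G_{i}$ consist of
$(j-i)L$ additional independent clauses, and define
\begin{equation*}
E_{i}=\E\min_{x}\big(AH_{G}(x)+H_{G_{i}}(x)+\#\{v\leq i:x_{v}=-1\}\big).
\end{equation*}
Then $\Phi _{n}(j)\geq -\theta E_{j}$, and $E_{0}=o(j)$ by (\ref{maxsat}).

To compare $E_{i}$ with $E_{i-1}$, consider the integer-valued function
$AH_{G}+H_{G_{i}}+\#\{v<i:x_{v}=-1\}$. Let $b\leq 1/2$ be the proportion of
literals that are false at all its minimizers. The penalty on $x_{i}$ raises
the minimum by one if the literal $x_{i}=1$ is among them, and leaves it
unchanged otherwise. The literals on the variables $i,\ldots ,n$ play symmetric
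roles, and they are at least half of all the literals. So the mean increase is
at most $2\E b$.

If instead we add $L$ random clauses, the minimum rises by at least one as soon
as one of them is made of such literals. When $nb\geq k$, this has conditional
probability at least $1-Q$, where $Q=\exp (-L(b/2)^{k})$. Since $2b\leq 1$, we
have $2b-(1-Q)\leq 2bQ\leq 4L^{-1/k}$. Thus
$E_{i}-E_{i-1}\leq 4L^{-1/k}+2k/n$, and it suffices to sum over $i$.
\end{proof}

For a weight $\omega $ and $t>0$, define
\begin{equation*}
b_{t}(G,\omega )=\frac{1}{2n}\#\{\text{literals }\ell \text{ on variables
outside }S:\mu _{G,\omega }(\ell )\leq e^{-t}\}.
\end{equation*}
We now show that a positive proportion of the variables is rarely frozen.

\begin{lemma}
\label{macro}For every $\eta \in (0,1)$ there are $\xi $, $\beta _{0}$ and $C$
such that the following holds for large $n$ under (\ref{star}). For all
$s\geq 1$, all weights with $|S|\leq s$, and all $t>0$,
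\begin{equation*}
P(b_{t}(G,\omega )\geq \eta )\leq C(t^{-14}+s^{2}n^{-7/4}).
\end{equation*}
\end{lemma}

\begin{proof}
Choose successively $L$, $J\geq 2$, $d$ and $\zeta $ so that
\begin{equation*}
4L^{-1/k}\leq \frac{\eta }{32},\quad \alpha +\frac{L}{J}<\alpha ^{\prime },\quad
\frac{2^{k}J}{d}\leq \frac{\eta }{32},\quad \zeta \leq \min \Big(\frac{\eta }{64},
\frac{1}{2J}\Big).
\end{equation*}
Apply Proposition \ref{PropLocal} to a single variable with the strong field of
$d$ clauses. This provides $\xi $, $\beta _{0}$ and $w$.

\textit{Step 1.} We show that $w+\zeta \leq \eta /8$. Take $\beta =\beta _{0}$,
for which (\ref{star}) holds when $n$ is large. Let $\theta $ and $y$ be the
parameters of the field, and put $j=\lfloor \xi n/\beta _{0}\rfloor $. For $i<j$
consider the weight $\omega _{i}=\exp (-\theta \#\{v\leq i:x_{v}=-1\})$, and let
$q=\mu _{G,\omega _{i}}(x_{i+1}=-1)$. The function
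$\theta \mapsto -\log (1-q+qe^{-\theta })$ is concave and vanishes at $0$, so
\begin{equation*}
\Phi _{n}(i)-\Phi _{n}(i+1)=-\E\log (1-yq)\geq \theta \,\E M_{y}(q)\geq \theta
(w-3\zeta -o(1)).
\end{equation*}
In the last inequality we used Proposition \ref{PropLocal} with $U=1$, the
symmetry of the literals outside $\{1,\ldots ,i\}$, and $i/n<\zeta $. Summing
over $i$,
\begin{equation*}
\Phi _{n}(j)\leq np_{\beta _{0}}-j\theta (w-3\zeta )+o(n).
\end{equation*}
On the other hand $Jj\leq n/2$, and Lemmas \ref{interp} and \ref{replace} give
\begin{equation*}
\Phi _{n}(j)\geq \Phi _{n-Jj}(0)+\Phi _{Jj}(j)-O(1)\geq (n-Jj)p_{\beta _{0}}
-4\theta L^{-1/k}j-o(n).
\end{equation*}
As $p_{\beta _{0}}\leq 1$ and $\theta \geq 2^{-k}d$, we conclude that
$w\leq 3\zeta +4L^{-1/k}+2^{k}J/d$, which proves the claim.

\textit{Step 2.} Let now $\beta $ satisfy (\ref{star}). If $|S|>\xi n/\beta $,
then $s^{2}n^{-7/4}\geq \xi ^{2}$ and there is nothing to prove. Otherwise,
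take $t\geq 1$ and apply (\ref{local}) with
$U=\mathbf{1}_{\{b_{t}(\cdot ,\omega )\geq \eta \}}$.

Outside the exceptional event of Proposition \ref{PropLocal}, the private
variables are uniform under $\mu _{G,\omega }$, so they do not contribute to
$b_{t+d}(G,\omega )$. Attaching the field multiplies the probability of any
literal on another variable by at most $e^{\theta }\leq e^{d}$. Therefore
\begin{equation*}
b_{t}(G^{+},\omega )\geq b_{t+d}(G,\omega ).
\end{equation*}
Moreover, with conditional probability at least $b_{t+d}(G,\omega )-\zeta $ we
have $\mu _{G,\omega }(\iota \ell )\leq e^{-t-d}$, and in this case
$\mu _{G^{+},\omega }(\iota \ell \text{ false})\geq 1/2$. It follows that
\begin{equation*}
\frac{\eta }{4}P(b_{t+d}(G,\omega )\geq \eta )\leq \frac{\eta }{8}
P(b_{t}(G,\omega )\geq \eta )+2n^{-10}.
\end{equation*}
By iteration, $P(b_{t}(G,\omega )\geq \eta )\leq C(2^{-t/d}+n^{-10})$, which is
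stronger than required.
\end{proof}

The assumption $k\geq 3$ allows us to pass from a positive proportion of the
variables to a single one.

\begin{proposition}
\label{tail}There are $\xi $, $\beta _{0}$ and $C$ such that the following holds
for large $n$ under (\ref{star}). For all $s\geq 1$, all weights with
$|S|\leq s$, all literals $\ell $ on a variable outside $S$, and all $t>0$,
\begin{equation}
P\big(\mu _{G,\omega }(\ell )\leq e^{-t}\big)\leq C(t^{-14}+s^{2}n^{-7/4}).
\label{tailb}
\end{equation}
\end{proposition}

\begin{proof}
We use Lemma \ref{macro} with a value of $\eta $ chosen below. For given $n$
and $\beta $, let $A$ be the smallest constant for which (\ref{tailb}) holds.
It is finite, because $A\leq n^{7/4}$.

Let $v$ be the variable of $\ell $, and let $G^{-}$ be obtained by deleting the
clauses that contain $v$. The law of $G^{-}$ is that of $G$ conditioned on an
event of probability $e^{-\alpha k}$. The number $\Delta $ of clauses
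containing the negation of $\ell $ is Poisson with mean $\alpha k/2$. Removing
that literal from them leaves independent uniform clauses
$e_{1},\ldots ,e_{\Delta }$ of length $k-1$ on the other variables, independent
of $G^{-}$. Put $\psi _{i}=1-\kappa \mathbf{1}_{\{e_{i}\text{ violated}\}}$ and
$\omega _{i}=\omega \psi _{1}\cdots \psi _{i}$. These weights involve at most
$s^{\prime }=s+k\Delta $ variables. Deleting clauses increases the partition
function, and so
\begin{equation}
\mu _{G,\omega }(\ell )\geq \frac{1}{2}\prod_{i=1}^{\Delta }\mu _{G^{-},\omega
_{i-1}}(\psi _{i})\geq \frac{1}{2}e^{-\beta \Delta }.  \label{cavity}
\end{equation}

Suppose that $t\geq 2$ and $\mu _{G,\omega }(\ell )\leq e^{-t}$. Then
$\Delta \geq 1$, and some factor of the product is at most $e^{-u}$, where
$u=t/(2\Delta )$. Every literal of the corresponding $e_{i}$ has
$\mu _{G^{-},\omega _{i-1}}$-probability at most $e^{-u}$. There are at most
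$2nb+2s^{\prime }$ such literals, where $b=b_{u}(G^{-},\omega _{i-1})$. Since
$e_{i}$ has at least two literals, this event has probability at most
$8b^{2}+8(s^{\prime }/n)^{2}$ given $G^{-},\Delta ,e_{1},\ldots ,e_{i-1}$.

Now use $b^{2}\leq \eta b+\mathbf{1}_{\{b\geq \eta \}}$, the definition of $A$,
and Lemma \ref{macro}. We find
\begin{equation*}
\E[b^{2}\mid \Delta ,e_{1},\ldots ,e_{i-1}]\leq e^{\alpha k}(\eta A+C_{\eta })
\big(u^{-14}+s^{\prime 2}n^{-7/4}\big).
\end{equation*}
Sum over $i\leq \Delta $ and average over $\Delta $, using
$s^{\prime }\leq s(1+k\Delta )$. This gives
\begin{equation*}
P\big(\mu _{G,\omega }(\ell )\leq e^{-t}\big)\leq (C_{0}\eta A+C_{\eta }^{\prime })
(t^{-14}+s^{2}n^{-7/4}),
\end{equation*}
where $C_{0}\geq 1$ depends only on $\alpha $ and $k$. The same inequality is
trivial for $t<2$ if $C_{\eta }^{\prime }\geq 2^{14}$. Hence
$A\leq C_{0}\eta A+C_{\eta }^{\prime }$, and we take $\eta =1/(2C_{0})$.
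\end{proof}

We can now remove the hypothesis (\ref{star}), by increasing $\beta $
continuously.

\begin{corollary}
\label{moments}Take $\beta =\beta _{n}$ and write $F=F_{\beta _{n}}$.

\begin{description}
\item[i)] $\E F/n\rightarrow p$, and $\E\mu _{G}(H_{G})=O(n^{-3/4})$.

\item[ii)] Let $T$ be a forest and $\ell $ a literal on one of its variables.
The random variables $F(G+\iota T)-F(G)$ and
$\log \mu _{G+\iota T}(\iota \ell )$ are bounded in $L^{4}$, uniformly in $n$
and $\iota $.
\end{description}
\end{corollary}

\begin{proof}
Let $\xi ,\beta _{0}$ be as in Proposition \ref{tail}, and suppose that
$\beta $ satisfies (\ref{star}). If $\ell $ is a literal of a clause $e$, then
$\mu _{G+e}(e\text{ violated})\leq e^{-\beta }/\mu _{G}(\ell )$. The Mecke
formula and (\ref{tailb}) with $t=\beta /2$ yield
\begin{equation}
-\frac{d}{d\beta }\E F_{\beta }=\E\mu _{G}(H_{G})\leq \alpha n\big(e^{-\beta /2}
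+P(\mu _{G}(\ell )\leq e^{-\beta /2})\big)\leq Cn\beta ^{-14},  \label{dbeta}
\end{equation}
because $n^{-7/4}\leq \beta ^{-14}$.

Fix $\beta _{1}\geq \beta _{0}$ with $C\beta _{1}^{-13}<\xi /2$. For large $n$ we
have $\E F_{\beta _{1}}\geq n(p-\xi /2)$. As long as (\ref{star}) holds,
(\ref{dbeta}) gives $\E F_{\beta }\geq \E F_{\beta _{1}}-Cn\beta _{1}^{-13}>n(p-\xi )$.
By continuity, these inequalities hold on the whole interval
$[\beta _{1},\beta _{n}]$. Since $\E F\leq \E F_{\beta _{1}}$ and $\beta _{1}$ is
arbitrarily large, $\E F/n\rightarrow p$. The second assertion of i) is
(\ref{dbeta}) at $\beta _{n}$.

For ii), let $S$ be the set of variables of $\iota T$, and let $\tau $ be an
assignment of $S$ satisfying $\iota T$ and $\iota \ell $. Both random variables
lie between $\log \mu _{G}(x_{S}=\tau )$ and $0$. By successive conditioning,
$-\log \mu _{G}(x_{S}=\tau )$ is a sum of $|S|$ terms
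$Y=-\log \mu _{G,\omega }(\ell ^{\prime })$, where $\omega $ is an indicator
involving fewer than $|S|$ variables, other than that of $\ell ^{\prime }$. By
(\ref{tailb}), $\E[(Y\wedge n^{1/4})^{4}]\leq C$. By (\ref{cavity}),
$Y\leq \log 2+n^{1/8}\Delta $, so that
$\E[Y^{4}\mathbf{1}_{\{Y>n^{1/4}\}}]\rightarrow 0$.
\end{proof}

\section{Central limit theorem for the Poisson formula}

In this section $\beta =\beta _{n}$, $F=F_{\beta _{n}}$ and $f_{j}=\E[D^{j}F]$.
Unless stated otherwise, $\iota $ is a uniform placement independent of $G$. A
sequence $U_{n}=U_{n}(G)$ is called \textit{insensitive} if it is bounded in
$L^{2}$ and, for every tree $T$,
\begin{equation*}
U_{n}(G+\iota T)-U_{n}(G)\rightarrow 0\quad \text{in probability.}
\end{equation*}
The next lemma takes the place of the convergence of $\Vert DF\Vert ^{2}$ to a
constant, which is the hypothesis used in \cite{NO}.

\begin{lemma}
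\label{factor}For every forest $T$ there is a constant $\gamma (T)$ such that,
for every insensitive sequence,
\begin{equation*}
\E\big[U_{n}\,(F(G+\iota T)-F(G))\big]-\gamma (T)\,\E U_{n}\underset{n\rightarrow
\infty }{\longrightarrow }0.
\end{equation*}
\end{lemma}

\begin{proof}
By truncation and the $L^{4}$ bound of Corollary \ref{moments}, we may assume
that $U_{n}$ is uniformly bounded, and then that $0\leq U_{n}\leq 1$.

Fix a literal $\ell $ on a variable of $T$, and put
$q_{n}=\mu _{G+\iota T}(\iota \ell \text{ false})$. Let $\mathcal{A}$ be the set
of $\phi \in C[0,1]$ such that $\E\phi (q_{n})$ converges and
$\mathrm{Cov}(U_{n},\phi (q_{n}))\rightarrow 0$. It is a closed subspace
containing the constants.

Attach to $\ell $ the weak field of index $d$. As $n\rightarrow \infty $, its
parameter $y$ converges to a number $y_{d}\in (0,1)$, and $y_{d}\rightarrow 0$ as
$d\rightarrow \infty $. Condition on the placement of the components of $T$ not
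containing $\ell $, and regard their Boltzmann factor as a weight. The placement
of the component of $\ell $ is then uniform, up to $O(1/n)$ in total variation.
Apply Proposition \ref{PropLocal} to this component. Condition (\ref{star})
holds for large $n$ by Corollary \ref{moments}. The density bound in i) and
insensitivity allow us to replace $U_{n}(G^{+})$ by $U_{n}(G)$ in
(\ref{local}). Using (\ref{My}) and the total variation bound in i), we get
\begin{equation*}
\limsup_{n\rightarrow \infty }\big|\E[U_{n}M_{y_{d}}(q_{n})]-w\,\E U_{n}\big|\leq
2\zeta .
\end{equation*}
This also holds with $U_{n}=1$ and the same $w$. Since $\zeta $ is arbitrary,
$M_{y_{d}}\in \mathcal{A}$ for all $d$.

Suppose that a signed measure $\nu $ on $[0,1]$ annihilates $\mathcal{A}$. The
power series $\sum_{j\geq 0}y^{j}\int q^{j+1}\nu (dq)$ vanishes at every
$y_{d}$, so it is identically zero. All the moments of $\nu $ vanish, and
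$\nu =0$. Hence $\mathcal{A}=C[0,1]$. By Corollary \ref{moments}, the two
properties defining $\mathcal{A}$ extend to $\phi (q)=\log (1-q)$.

To finish, add the clauses of $T$ one at a time. If $\ell $ is a literal of the
clause $e$, then, for any formula $G^{\prime }$,
\begin{equation*}
F(G^{\prime }+e)-F(G^{\prime })=\log \mu _{G^{\prime }}(\ell )-\log \mu
_{G^{\prime }+e}(\ell ).
\end{equation*}
Thus $F(G+\iota T)-F(G)$ is a finite signed sum of terms of the type just
treated.
\end{proof}

Let $\mathcal{T}_{j}$ be the set of $j$-tuples of clauses that form a tree. If
$T=(e_{1},\ldots ,e_{j})$ is such a tuple and $T_{I}=\sum_{i\in I}e_{i}$, then
\begin{equation}
D_{T}^{j}F=\sum_{I\subseteq \{1,\ldots ,j\}}(-1)^{j-|I|}\big(F(G+T_{I})-F(G)\big).
\label{diff}
\end{equation}
So $D_{T}^{j}F$ is bounded in $L^{4}$, and Lemma \ref{factor} applies to it.
In particular $f_{j}$ converges on each isomorphism class of trees, and the
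limits
\begin{equation}
\gamma =\lim_{n\rightarrow \infty }\E[D_{e}F],\qquad \sigma _{j}^{2}=
\lim_{n\rightarrow \infty }\frac{1}{n\,j!}\int_{\mathcal{T}_{j}}f_{j}^{2}\,
d\lambda ^{j}  \label{sigmaj}
\end{equation}
exist. By (\ref{energy}) with $i=1$, we also have
\begin{equation}
\sum_{j>J}\frac{1}{j!}\int f_{j}^{2}\,d\lambda ^{j}\leq \frac{1}{J}\int
\E[(D_{e}F)^{2}]\lambda (de)\leq \frac{Cn}{J}.  \label{high}
\end{equation}
The remaining part of each kernel is negligible.

\begin{lemma}
\label{nontree}For every $j$,
$\int_{\mathcal{T}_{j}^{c}}f_{j}^{2}\,d\lambda ^{j}=o(n)$.
\end{lemma}

\begin{proof}
Split a tuple into the component $T$ of its first clause, with $i$ clauses, and
the remaining $r=j-i$ clauses, which share no variable with $T$. By (\ref{cov}),
\begin{equation}
\int f_{j}(T,\cdot )^{2}\,d\lambda ^{r}\leq r!\,\E[(D_{T}^{i}F)^{2}].
\label{bessel}
\end{equation}
The connected tuples $T$ that are not trees have measure $O(1)$, and
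$|D_{T}^{i}F|\leq 2^{i}\beta _{n}$. Their total contribution is $O(n^{1/4})$.

Suppose now that $T$ is a tree and $r\geq 1$. For an $r$-tuple $\mathbf{e}$,
the value $f_{j}(\iota T,\mathbf{e})$ is the same for all placements $\iota $
that share no variable with $\mathbf{e}$. Call it $g(\mathbf{e})$. Let
$g_{\iota }$ be equal to $g$ on the tuples disjoint from $\iota T$, and to zero
elsewhere. The trees have measure $O(n)$, so it is enough to show that
$\int g_{\iota }^{2}d\lambda ^{r}\rightarrow 0$.

A uniform placement meets a given $\mathbf{e}$ with probability $O(1/n)$. By
symmetry,
\begin{equation*}
\int (g-g_{\iota })^{2}d\lambda ^{r}\leq \frac{C}{n}\int g^{2}d\lambda ^{r}
\end{equation*}
for every $\iota $. Together with (\ref{bessel}), this shows that the centered
variable $U_{n}=I_{r}(g)$ is bounded in $L^{2}$.

It is also insensitive. Indeed, $U_{n}(G+\iota T^{\prime })-U_{n}(G)$ is the sum
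of the iterated derivatives of $U_{n}$ along the nonempty subsets of clauses of
$\iota T^{\prime }$. By (\ref{energy}), each integral
$\int \E[(D^{l}U_{n})^{2}]d\lambda ^{l}$ is bounded, whereas the copies of a
nonempty forest have measure at least $cn$. So each of these derivatives has
mean square $O(1/n)$ at a uniform placement.

Consequently, by duality and Lemma \ref{factor},
\begin{equation*}
\int g_{\iota }^{2}\,d\lambda ^{r}=\E[I_{r}(g_{\iota })D_{\iota T}^{i}F]
=\E[U_{n}D_{\iota T}^{i}F]+O(n^{-1/2})\longrightarrow 0.
\end{equation*}
\end{proof}

\begin{theorem}
\label{poisson}The number $\sigma ^{2}=\sum_{j\geq 2}\sigma _{j}^{2}$ is finite
and positive. If $\mathcal{N}_{1},\mathcal{N}_{2}$ are independent standard
normal variables, then
\begin{equation*}
\Big(\frac{F-\E F}{\sqrt{n}},\frac{N-\alpha n}{\sqrt{n}}\Big)
\overset{\mathcal{L}}{\underset{n\rightarrow \infty }{\longrightarrow }}
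\big(\sigma \mathcal{N}_{1}+\gamma \sqrt{\alpha }\,\mathcal{N}_{2},\sqrt{\alpha }
\,\mathcal{N}_{2}\big).
\end{equation*}
\end{theorem}

\begin{proof}
Finiteness follows from (\ref{high}). Fix a real number $a$, and put
$X=F-\E F+a(N-\alpha n)$. Its kernels $\tilde{f}_{j}$ coincide with $f_{j}$,
except that $\tilde{f}_{1}=f_{1}+a$. By the Cram\'{e}r--Wold theorem and the
asymptotic normality of $N$, we have to prove that $X/\sqrt{n}$ converges in
law to $N(0,v)$, where $v=\alpha (\gamma +a)^{2}+\sigma ^{2}$.

Fix $t$, and set $U_{n}=e^{itX/\sqrt{n}}$ and $\varphi _{n}(t)=\E U_{n}$. One
clause changes $X$ by $O(n^{1/8})$, so the real and imaginary parts of $U_{n}$
are insensitive. We apply (\ref{cov}) to
$\varphi _{n}^{\prime }(t)=i\E[XU_{n}]/\sqrt{n}$. By the Cauchy--Schwarz
inequality, (\ref{high}) and Lemma \ref{nontree}, for every $J$,
\begin{equation*}
\varphi _{n}^{\prime }(t)=\frac{i}{\sqrt{n}}\sum_{j=1}^{J}\frac{1}{j!}
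\int_{\mathcal{T}_{j}}\tilde{f}_{j}\,\E[D^{j}U_{n}]\,d\lambda ^{j}+O(J^{-1/2})+o(1).
\end{equation*}
For $T\in \mathcal{T}_{j}$, write $D_{T}^{j}U_{n}$ as in (\ref{diff}) and expand
the exponentials. The increments of $X$ are bounded in $L^{2}$, and therefore
\begin{equation*}
\E[D_{T}^{j}U_{n}]=\frac{it}{\sqrt{n}}\E[U_{n}D_{T}^{j}X]+O(n^{-1})
=\frac{it}{\sqrt{n}}\big(\tilde{f}_{j}(T)\varphi _{n}(t)+o(1)\big).
\end{equation*}
The last equality follows from Lemma \ref{factor}, since the expectation
depends only on the isomorphism class of $T$. Using (\ref{sigmaj}), and letting
first $n$ and then $J$ tend to infinity, we obtain
\begin{equation*}
\varphi _{n}^{\prime }(t)+vt\varphi _{n}(t)\longrightarrow 0.
\end{equation*}
The left-hand side is bounded on compact sets, because $\E X^{2}=O(n)$.
Multiplying by $e^{vt^{2}/2}$ and integrating gives
$\varphi _{n}(t)\rightarrow e^{-vt^{2}/2}$.

It remains to see that $\sigma >0$. Otherwise $f_{j}\rightarrow 0$ on every tree
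with $j\geq 2$ clauses. Let $T$ consist of $d$ clauses that share one literal
$\ell $ and are otherwise disjoint. Every nonempty subset of them is a tree, and
$F(G+T)-F(G)$ is the sum of the iterated derivatives along these subsets. Hence
$\gamma (T)=d\gamma $. By Jensen's inequality, $\gamma \leq \log (1-2^{-k})<0$.
But $F(G+T)-F(G)\geq \log \mu _{G}(\ell )$, so Corollary \ref{moments} bounds
$\gamma (T)$ from below independently of $d$. This is a contradiction for large
$d$.
\end{proof}

\section{Main result}

We return to hard constraints and to $m=\lfloor \alpha n\rfloor $ clauses.

\begin{theorem}
\label{TheoMain}Let $k\geq 3$ and $0<\alpha <\alpha _{s}$. Then:

\begin{description}
\item[i)] $P(Z_{n}=0)=O(n^{-3/4})$, and $n^{-1}\log Z_{n}$ converges in
probability to $p=\lim_{\beta \rightarrow \infty }p_{\beta }(\alpha )$.

\item[ii)] With the constant $\sigma \in (0,\infty )$ of Theorem \ref{poisson},
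\begin{equation*}
\frac{\log Z_{n}-\E[\log Z_{n}\mid Z_{n}>0]}{\sqrt{n}}
\overset{\mathcal{L}}{\underset{n\rightarrow \infty }{\longrightarrow }}
N(0,\sigma ^{2}).
\end{equation*}
\end{description}
\end{theorem}

\begin{proof}
Take an infinite sequence of independent uniform clauses, independent of $N$,
and let $G$ consist of the first $N$ of them. Let $Y_{j}$ be the logarithm of
the number of solutions of the first $j$ clauses, with $Y_{j}=0$ if there is
none. The sequence $Y_{j}$ is nonincreasing and takes values in $[0,n\log 2]$.

\textit{Step 1.} At $\beta =\beta _{n}$ we have $Z(G)=e^{F}\mu _{G}(H_{G}=0)$. By
Corollary \ref{moments}, the event $A=\{\mu _{G}(H_{G}=0)<1/2\}$ has probability
$O(n^{-3/4})$. Outside $A$ the formula is satisfiable and
$|Y_{N}-F|\leq \log 2$. Since $\E F=O(n)$ and $\mathrm{Var}\,F=O(n)$,
\begin{equation*}
\E|Y_{N}-F|\leq \log 2+CnP(A)+(CnP(A))^{1/2}=O(n^{1/4}).
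\end{equation*}
Thus Theorem \ref{poisson} remains true for $(Y_{N}-\E F)/\sqrt{n}$, and this
sequence is uniformly integrable. Moreover,
$P(Z_{n}=0)\leq P(A)/P(N\geq m)=O(n^{-3/4})$.

\textit{Step 2.} For $\varepsilon >0$ consider the events
\begin{equation*}
A_{+}=\{m\leq N\leq m+\varepsilon \sqrt{n}\},\qquad A_{-}=\{m-\varepsilon \sqrt{n}
\leq N\leq m\}.
\end{equation*}
They are independent of $Y_{m}$, and their probabilities have positive limits.
By monotonicity, for every real $z$,
\begin{equation*}
P(Y_{N}\leq z\mid A_{-})\leq P(Y_{m}\leq z)\leq P(Y_{N}\leq z\mid A_{+}).
\end{equation*}
Take $z=\E F+u\sqrt{n}$. By Step 1, both bounds converge as
$n\rightarrow \infty $, and both limits tend to $P(\sigma \mathcal{N}_{1}\leq u)$
as $\varepsilon \rightarrow 0$. Hence $(Y_{m}-\E F)/\sqrt{n}$ converges in law to
$N(0,\sigma ^{2})$. As $\E F/n\rightarrow p$, this completes the proof of i).

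The same inequalities with $\varepsilon =1$ show that $(Y_{m}-\E F)/\sqrt{n}$ is
uniformly integrable. So $\E Y_{m}=\E F+o(\sqrt{n})$. Finally,
\begin{equation*}
\E[\log Z_{n}\mid Z_{n}>0]=\frac{\E Y_{m}}{P(Z_{n}>0)}=\E Y_{m}+O(n^{1/4}),
\end{equation*}
and ii) follows.
\end{proof}

\begin{remark}
For $\alpha >\alpha _{s}$ there are no solutions with probability tending to
one, so the theorem leaves out only the density $\alpha _{s}$ itself. By i), the
entropy of the solutions is the limit as $\beta \rightarrow \infty $ of the free
energy studied in \cite{Pa1}. Our argument gives no rate of convergence, and it
identifies $\sigma ^{2}$ only through the series over trees defined by
(\ref{sigmaj}).
\end{remark}

\end{document}
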